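\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MM}{MM}
\DeclareMathOperator{\sz}{sz}
\DeclareMathOperator{\OPT}{OPT}

\title{A Semidefinite Program Solver\\ in Current Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dense linear program can be solved to high accuracy in about the time needed to form one Newton system [Cohen, Lee, Song STOC'19; van den Brand SODA'20]. We prove the analogous statement for semidefinite programs with $n\times n$ matrices and $m\ge n$ constraints, under the current bounds for matrix multiplication. Let $\cN$ be the cost of the matrix products that form one Newton system. For every $m$, our randomized algorithm reaches accuracy $\delta$ in $(\cN+(mn)^{1.5}+n^3)\,n^{o(1)}\log(n/\delta)$ expected arithmetic operations. For $m=\Theta(n)$ the exponent is that of multiplying an $n\times n^2$ by an $n^2\times n$ matrix, whatever its value turns out to be. It is currently at most $3.125$, while the input has size $n^3$ and the solver of Jiang et al.\ [FOCS'20] has exponent $3.5$.

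The main tool is a data-structure that approximates the projection onto an arbitrary space of symmetric matrices, while reading only a small part of the constraints per query. We combine it with a recursive central path method that keeps one projection fixed until the duality gap has dropped by a constant factor.
\end{abstract}

\section{Introduction}

A semidefinite program (SDP) is given by symmetric $n\times n$ matrices $C,A_1,\dots,A_m$ and $b\in\R^m$:
\begin{equation}\label{eq:sdp}
\OPT=\min\{\ip CX:\ \ip{A_i}X=b_i\text{ for }i=1,\dots,m,\ X\succeq0\}.
\end{equation}
Interior point methods solve it in $\tO(\sqrt n)$ iterations per bit of accuracy \cite{NN94,NT97}. Each iteration solves a Newton system with matrix $(\tr(WA_iWA_j))_{i,j}$ for some $W\succ0$. Write $\MM(p,q,r)$ for the cost of multiplying a $p\times q$ by a $q\times r$ matrix. Forming the Newton matrix once then costs
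\[
\cN:=\MM(mn,n,n)+\MM(m,n^2,m).
\]

For linear programs, one does not have to pay for the $\sqrt n$ iterations separately. This was shown by Cohen, Lee and Song \cite{CLS19}, made deterministic by van den Brand \cite{Bra20}, and refined in \cite{JSWZ21,Son26}. The paper \cite{Bra20} ends by asking whether SDP solvers can be accelerated in the same way.

Two partial answers are known; we omit subpolynomial and accuracy factors. Jiang, Kathuria, Lee, Padmanabhan and Song \cite{JKLPS20} obtain time $\sqrt n(mn^2+m^\omega+n^\omega)$, where $\omega$ is the matrix multiplication exponent. Their method still reads the whole input $\sqrt n$ times. Huang, Jiang, Song, Tao and Zhang \cite{HJSTZ22} obtain $\sqrt n(m^2+n^4)+m^\omega+n^{2\omega}$, which matches the current bound on $\cN$ only when $m$ is close to $n^2$. For small $m$ there are also cutting plane methods, with time $m(mn^2+m^2+n^\omega)$ \cite{LSW15,JLSW20}.\footnote{Song and Zhang \cite{SZ26} very recently gave an SDP solver based on a matrix version of the Lee--Sidford barrier. We have not compared our bound with theirs.} So we ask: \emph{can a dense SDP be solved in the time of forming one Newton system, also when $m$ is far below $n^2$?}

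Under the current matrix multiplication bounds, we show that the answer is yes for all $m\ge n$.

\begin{theorem}\label{thm:main}
Suppose that $A_1,\dots,A_m$ are linearly independent and that \eqref{eq:sdp} has an optimal solution of trace at most $R$. Given $R$ and $0<\delta\le1$, a randomized algorithm computes $X\succeq0$ with
\[
\ip CX\le\OPT+\delta R\|C\|\qquad\text{and}\qquad|\ip{A_i}X-b_i|\le\delta\,(R\|A_i\|+|b_i|)\ \text{ for all }i
\]
in expected time $\big(\cN+(mn)^{1.5}+n^3\big)\,n^{o(1)}\log(n/\delta)$. Here $\|\cdot\|$ is the operator norm.
\end{theorem}

\begin{remark}
For $m=\Theta(n)$ the two extra terms are at most the input size, so the bound follows every future improvement of matrix multiplication. If $\omega=2$, it is almost linear. Currently $\omega\le9/4$ \cite{Ope26}, and $\MM(n,n^k,n)\le n^{1+k+1/(4k)+o(1)}$ for $k\ge1/2$ (\cite{Uzn26}, as quoted in \cite{Son26}). For $m=n^a$ with $1\le a\le2$, this bounds the exponent of $\cN$ by $2+a+a^2/8$. That exceeds the exponent of $(mn)^{1.5}$ by $(a-2)^2/8\ge0$, so it is the exponent of our solver:
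\begin{center}
\begin{tabular}{l|cccc}
 & $m=n$ & $m=n^{1.5}$ & $m=n^{1.75}$ & $m=n^2$\\\hline
input size & $3$ & $3.5$ & $3.75$ & $4$\\
best of \cite{JKLPS20,HJSTZ22,JLSW20} & $3.5$ & $4$ & $4.438$ & $4.5$\\
Theorem~\ref{thm:main} & $3.125$ & $3.782$ & $4.133$ & $4.5$
\end{tabular}
\end{center}
The improvement over these solvers is polynomial for all $1/2<a<2$. We count operations on real numbers (Section~\ref{sec:prelim}) and make no claim about bit complexity.
\end{remark}

\paragraph{Technical Ideas}
The solvers of \cite{CLS19,Bra20} maintain a projection under low-rank updates. For SDPs, even a rank-one change of $W$ changes $W\otimes W$ by rank $\Theta(n)$, and evaluating its effect exactly touches the entire input. We therefore keep the projection fixed for a whole phase, and we almost never apply it exactly. Instead we approximate it at many accuracies, such that a version that is $k$ times more expensive is used $k$ times less often. The main difficulty is to find a notion of accuracy that both the data-structure and the optimization method can work with.

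Several ingredients have precedents. Song \cite{Son26} solves linear programs through a fixed-point equation in a projection, with a Bregman divergence as the measure of progress. Parametrizing complementary pairs by one variable is the idea of smoothing methods \cite{CH93}, and exponential potentials are central to \cite{CLS19,Bra20}. Our recursion nests Bregman proximal point methods \cite{Eck93} and estimates differences from a reference point, as in variance reduction for games \cite{CJST19}. Hierarchies of sketches were used for linear systems in \cite{DMY25}. Lemma~\ref{lem:heavy} is a matrix analogue of the row reweightings of \cite{CLMMPS15,CP15}, and its potential is a volumetric barrier \cite{NN94,Ans00}. Our contributions are the data-structure of Theorem~\ref{thm:ds} and a central path method that needs nothing more than its guarantee.

\section{Outline}

This section gives intuition for the case $m=n$. The proofs do not depend on it.

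\subsection{One Projection per Phase}

After rescaling, the current primal and dual solutions are the same matrix $V$. Let $L$ be the span of the rescaled constraints, $P$ the orthogonal projection onto $L$, and $P^\perp=I-P$. A pair $(X,S)$ satisfies the linear constraints if and only if $F:=P(X-V)-P^\perp(S-V)$ vanishes. We put $X\approx e^{\Theta}$ and $S=e^{-\Theta}$, so that $XS\approx I$ holds automatically. To reduce the gap by a constant factor, it then suffices to solve
\[
F(\Theta)+\sigma\Theta=0\qquad\text{for }\sigma\approx1/\log n .
\]

\subsection{Projection Sketch (Details in Section~\ref{sec:ds})}

Given the changes $U$ and $S$ of the primal and dual matrix, we want the change $PU-P^\perp S$ of $F$. Suppose that the output has Frobenius norm $1$ and the inputs have trace norm $\sqrt k$. We will estimate the output in time about $mnk$, which is a $k/n$ fraction of the input size.

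The basic operation samples $nk$ coefficients of a matrix in a randomly signed Hadamard basis. The resulting error is spread over the whole spectrum, so its operator norm is small. However, applying $P$ can concentrate the error again, for example when $L$ contains many matrices with a large first row. We show that a suitable $k$-dimensional subspace of $\R^n$ is responsible for this, and we treat that subspace exactly. The remaining error may still be concentrated, but it equals $PE$ for a matrix $E$ that is not. This turns out to be enough.

\subsection{Recursive Central Path Method (Details in Section~\ref{sec:path})}

An equation with regularization $\sigma$ reduces to about $B$ equations with regularization $B\sigma$. Once $\sigma\gg n$, one explicit step solves it. The level with regularization $\sigma$ is thus visited about $\sigma$ times. On this level the method controls $\|\Delta F\|_F^2+\frac\sigma n(\|\Delta X\|_{\tr}+\|\Delta S\|_{\tr})^2$, so the sketch with $k\approx n/\sigma$ is accurate enough. Each level therefore costs about $\sigma\cdot mn\cdot n/\sigma=mn^2$ in total.

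\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation}
We write $\ip MN=\tr(M^\top N)$, and $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_{\tr}$ for the operator, Frobenius and trace norm. The symbols $\lesssim$ and $\tO$ hide powers of $\log n$, and w.h.p.\ means with probability $1-n^{-c}$ for any desired constant $c$. By Lemma~\ref{lem:init} we may assume that $n$ is a sufficiently large power of two. Since $m\le n^2$, the parameters
\[
\bar m:=\max\{m,n\},\qquad\beta:=\sqrt{n/\bar m}
\]
satisfy $n^{-1/2}\le\beta\le1$.

\paragraph{Model}
Real arithmetic, square roots, $\exp$, $\ln$, and uniform or Gaussian samples have unit cost. We charge $O(n^3)$ for the eigendecomposition of a symmetric $n\times n$ matrix. Up to factors $n^{o(1)}$, the function $\MM$ is symmetric in its arguments, and a Cholesky factor of order $m$ and its inverse cost $m^\omega\le\cN$. So in time $\cN n^{o(1)}$ we can conjugate $m$ matrices by a common matrix, orthonormalize them, and sum their squares.

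\paragraph{Functions of matrices}
Let the symmetric matrices $\Theta,\Theta'$ have eigenvalues $\theta_i,\theta'_j$ and orthonormal eigenvectors $z_i,z'_j$. The numbers $p_{ij}=\ip{z_i}{z'_j}^2$ form a doubly stochastic matrix, and $\ip{f(\Theta)}{g(\Theta')}=\sum_{i,j}p_{ij}f(\theta_i)g(\theta'_j)$ for all scalar functions $f,g$. In particular,
\begin{equation}\label{eq:double}
\ip{f(\Theta)-f(\Theta')}{g(\Theta)-g(\Theta')}=\sum_{i,j}p_{ij}\,(f(\theta_i)-f(\theta'_j))(g(\theta_i)-g(\theta'_j)).
\end{equation}
Hence scalar Lipschitz bounds carry over to the Frobenius norm.

\paragraph{Random matrices}
We use three known results. All dimensions are polynomial in $n$.

\begin{lemma}[\cite{Tro15}]\label{lem:tropp}
(a) For fixed matrices $M_i$ and independent random signs or standard Gaussians $g_i$, we have $\|\sum g_iM_i\|\lesssim\max\{\|\sum M_iM_i^\top\|,\|\sum M_i^\top M_i\|\}^{1/2}$, both w.h.p.\ and in expectation.
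(b) If independent random matrices satisfy $\|Z_i\|\le a$ and $\sum\E\|Z_i\|^2\le a^2$, then w.h.p.\ $\|\sum(Z_i-\E Z_i)\|\lesssim a$.
\end{lemma}

\begin{lemma}[{\cite[Section 10.3]{HMT11}}]\label{lem:hmt}
Let $M\in\R^{n\times n}$ have singular values $s_1\ge s_2\ge\dots$, let $4\le r\le n/2$, and let $Q$ be the orthogonal projection onto the range of $M\Omega$ for a Gaussian $n\times2r$ matrix $\Omega$. With probability $1-O(e^{-r})$,
$\|(I-Q)M\|=O\big(s_{r+1}+(\tfrac1r\sum_{j>r}s_j^2)^{1/2}\big)=O(\|M\|_{\tr}/r)$.
\end{lemma}

A \emph{random Hadamard basis} of $\R^N$ consists of the rows of $HD$, where $H$ is the orthogonal Hadamard matrix and $D$ is diagonal with independent random signs. Changing to or from this basis costs $\tO(N)$.

\begin{lemma}[\cite{ORS18}]\label{lem:ors}
Let $\cK\subset\R^N$ have radius $O(1)$ and width $w=\E\sup_{x\in\cK}\ip gx$, where $g$ is standard Gaussian. Let $\Psi$ consist of $q=\tO((1+w^2)/\eps^2)$ random vectors of a random Hadamard basis as rows (all $N$ of them if $q$ would exceed $N$), scaled by $\sqrt{N/q}$. Then w.h.p.\ $|\|\Psi x\|_2^2-\|x\|_2^2|\le\eps$ for all $x\in\cK$.
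\end{lemma}

If $\cK$ is convex and symmetric, polarization shows that $\Psi$ also preserves inner products on $\cK$ up to $2\eps$.

\section{Projection Sketch}\label{sec:ds}

In this section $L$ is a space of symmetric matrices with orthonormal basis $A_1,\dots,A_m$. We write $\cA M=(\ip{A_i}M)_i$, $\cA^*y=\sum y_iA_i$, $P=\cA^*\cA$ and $P^\perp=I-P$. For $k>0$, a pair $(U,S)$ of symmetric matrices, and a matrix $E$, define
\[
\|(U,S)\|_k:=\max\Big\{\|PU-P^\perp S\|_F,\ \frac{\|U\|_{\tr}+\|S\|_{\tr}}{\sqrt k},\ \frac{\|U\|_F}{\beta\sqrt k}\Big\},
\qquad
\|E\|_k^*:=\max_{\|(U,S)\|_k\le1}\ip E{U-S}.
\]
Note that $P(U-S)=(PU+P^\perp S)-S$ and $\|PU+P^\perp S\|_F=\|PU-P^\perp S\|_F$. This gives
\begin{equation}\label{eq:dual}
\|E\|_k^*\le\sqrt k\,\|E\|\qquad\text{and}\qquad\|PE\|_k^*\le\sqrt k\,\|E\|+\|E\|_F .
\end{equation}
We also have $\|E\|_k^*\le\sqrt B\,\|E\|_{k/B}^*$ for $B\ge1$.

\begin{theorem}\label{thm:ds}
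For $k>0$ and $1/n\le\eps<1$ there is a data-structure with the following operations.
\begin{itemize}
\item \textsc{Initialize}$(L,k,\eps)$ takes $(\cN+n^3)\,n^{o(1)}\eps^{-O(1)}$ time.
\item \textsc{Query}$(U,S)$ returns a symmetric matrix $\widehat F$ such that w.h.p.
\[
\|\widehat F-(PU-P^\perp S)\|_k^*\le\eps\,\|(U,S)\|_k .
\]
It accesses $U$ and $S$ through $\tO(\lceil k\rceil\eps^{-2})$ matrix-vector products and takes $\tO(\bar mn\lceil k\rceil\eps^{-4})$ further time.
\end{itemize}
The queries may depend on earlier answers.
\end{theorem}

We prepare two tools in Sections~\ref{sub:heavy} and~\ref{sub:sample}. Section~\ref{sub:correct} describes the data-structure and proves it correct, and Section~\ref{sub:time} bounds its complexity.

\subsection{Removing Heavy Directions}\label{sub:heavy}

For a linear map $\cT$ on $\R^{n\times n}$ and an orthonormal basis $(e_l)$ of $\R^{n\times n}$, let
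\[
v(\cT):=\max\Big\{\Big\|\sum_l\cT(e_l)\cT(e_l)^\top\Big\|,\Big\|\sum_l\cT(e_l)^\top\cT(e_l)\Big\|\Big\},\qquad v_F(\cT):=\sum_l\|\cT(e_l)\|_F^2 .
\]
These numbers do not depend on the basis. We have $v(I)=n$. Extending $(A_i)$ to a basis shows $v(P)\le n$ and $v_F(P)=m$.

\begin{lemma}\label{lem:heavy}
Given $1\le r<n$, we can compute in time $(\cN+n^3)n^{o(1)}$ an orthogonal projection $\Pi$ on $\R^n$, with kernel of dimension at most $r$, for which there exists a linear map $\cT$ with
\[
P\cT(M)=P(\Pi M\Pi)\ \text{ for all }M,\qquad v(\cT)\le16m/r,\qquad v_F(\cT)\le4m .
\]
\end{lemma}

\begin{proof}
For $\Lambda\succ0$, let $Q_1,\dots,Q_m$ be an orthonormal basis of $\Lambda^{-1/2}L\Lambda^{-1/2}$ and put $K:=I+\frac rm\sum_iQ_i^2$. Then $\tr K=n+r$. We will find $\Lambda$ in $\mathcal D:=\{\Lambda\succeq I,\ \tr\Lambda\le n+r\}$ with $K\preceq4\Lambda$.

\emph{Such a $\Lambda$ suffices.} Let $\Pi$ project onto the eigenvectors of $\Lambda$ with eigenvalue at most $2$. At most $r$ eigenvalues are larger. The matrices $Y_i=\Lambda^{1/2}Q_i\Lambda^{1/2}$ form a basis of $L$, and $Z_i=\Lambda^{-1/2}Q_i\Lambda^{-1/2}$ satisfies $\ip{Z_i}{Y_j}=\ip{Q_i}{Q_j}$. So $\cT(M):=\sum_i\ip{Y_i}{\Pi M\Pi}Z_i$ has the same inner products with $L$ as $\Pi M\Pi$. The map $M\mapsto(\ip{Y_i}{\Pi M\Pi})_i$ has norm at most $\|\Lambda^{1/2}\Pi\|^2\le2$, hence $\sum_l\cT(e_l)^2\preceq4\sum_iZ_i^2$. Both bounds now follow from $\|Z_i\|_F\le1$ and
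$\sum_iZ_i^2\preceq\Lambda^{-1/2}(\sum_iQ_i^2)\Lambda^{-1/2}\preceq\frac{4m}rI$.

\emph{The iteration.} Start with $\Lambda=I$ and repeat
\[
\Lambda\leftarrow\tfrac12\big(\Lambda+(\Lambda^{1/2}K\Lambda^{1/2})^{1/2}\big).
\]
This stays in $\mathcal D$, because $\Lambda^{1/2}K\Lambda^{1/2}\succeq I$ and $\|K^{1/2}\Lambda^{1/2}\|_{\tr}\le\sqrt{\tr K\tr\Lambda}$. We measure progress by
\[
f(\Lambda):=\frac r{2m}\ln\det\big(\tr(\Lambda^{-1}A_i\Lambda^{-1}A_j)\big)_{i,j}+\tr\Lambda-\ln\det\Lambda .
\]
For $N\succ0$ let $d(N):=f(\Lambda^{1/2}N\Lambda^{1/2})-f(\Lambda)$. Rotate the $Q_i$ so that $(\tr(N^{-1}Q_iN^{-1}Q_j))_{i,j}$ is diagonal, with entries $h_i$. This does not change $K$, and
$d(N)=\frac r{2m}\sum_i\ln h_i+\ip\Lambda{N-I}-\tr\ln N$.
In an eigenbasis of $N$, with eigenvalues $n_a$, the number $h_i=\sum_{a,c}(Q_i)_{ac}^2/(n_an_c)$ is a weighted average. Jensen's inequality and $\ln h\le h-1$ give $-2\ip{Q_i^2}{\ln N}\le\ln h_i\le\ip{Q_i^2}{N^{-2}-I}$. Together with $-\ln x\le(x^{-2}-1)/2$, we get
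\begin{equation}\label{eq:models}
\ip\Lambda{N-I}-\ip K{\ln N}\ \le\ d(N)\ \le\ \ip\Lambda{N-I}+\tfrac12\ip K{N^{-2}-I}.
\end{equation}

The convex function $g(N):=\ip\Lambda{N-I}+\ip K{N^{-1}-I}$ is minimized by the solution $N_0\succ0$ of $N_0\Lambda N_0=K$. Its minimum is $-\zeta$, where $\zeta:=\|\Lambda^{1/2}(N_0-I)\|_F^2$. Our update corresponds to $N=(I+N_0)/2$. Since $N^{-2}\preceq N_0^{-1}$, the upper bound in \eqref{eq:models} shows that $f$ decreases by at least $\zeta/2$.

Now let $\Lambda^{1/2}N_*\Lambda^{1/2}$ minimize $f$ on $\mathcal D$, so $N_*\preceq nI$, and let $\tau=1/(2+\ln n)$. For $0<x\le n$ we have
\[
(1+\tau(x-1))^{-1}-1\le-\tau\ln x .
\]
Indeed, this is equivalent to $(x-1)(1-\tau\ln x)\ge\ln x$. For $x\le1$ it follows from $\ln x\le2(x-1)/(x+1)$, and for $x=e^t\ge1$ from $e^t-1\ge t+t^2/2$. By the lower bound in \eqref{eq:models},
$-\zeta\le g(I+\tau(N_*-I))\le\tau\,d(N_*)$.
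So each update shrinks $f-\min_{\mathcal D}f$ by a factor $1-\tau/2$. The same lower bound shows that this difference starts below $2n\ln n$, and $\zeta$ is at most twice the difference. Hence $\zeta\le1$ after $O(\log^2n)$ updates. At that point $z^\top Kz=\|\Lambda^{1/2}N_0z\|_2^2\le(\|\Lambda^{1/2}z\|_2+\|z\|_2)^2\le4z^\top\Lambda z$ for all $z$.
\end{proof}

\subsection{Sampling}\label{sub:sample}

Let $N=n^2$ and let $W_1,\dots,W_N$ be a random Hadamard basis of $\R^{n\times n}$. Each $W_j$ has independent entries $\pm1/n$. So for a fixed linear map $\cT$, Lemma~\ref{lem:tropp}(a) gives w.h.p.
\begin{equation}\label{eq:flat}
\|\cT(W_j)\|\lesssim\sqrt{v(\cT)/N}\quad\text{and}\quad\|\cT(W_j)\|_F\lesssim\sqrt{v_F(\cT)/N}\qquad\text{for all }j.
\end{equation}
For the second bound, view matrices as column vectors.

\begin{lemma}\label{lem:sample}
Let $4\le q\le N$. There is a procedure \textsc{Sample}$(M)$ that reads $\tO(q)$ coefficients $\ip M{W_j}$ and returns a combination $\widehat M$ of at most $q$ basis matrices. For every $M$ and every $\cT$ satisfying \eqref{eq:flat}, w.h.p.\ over the fresh randomness of the procedure,
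\[
\|\cT(\widehat M-M)\|\lesssim\sqrt{v(\cT)/q}\,\|M\|_F,\qquad\|\cT(\widehat M-M)\|_F\lesssim\sqrt{v_F(\cT)/q}\,\|M\|_F .
\]
\end{lemma}

\begin{proof}
Let $c_j=\ip M{W_j}$ and $\ell=\Theta(\log n)$. Draw $q\ell$ uniform indices and let $\vartheta$ be the $2\ell$-th largest of the sampled values $|c_j|$. By Chernoff bounds, w.h.p.\ this sample has position between $\lceil N/q\rceil$ and $\lceil4N/q\rceil$ in a fixed decreasing order of all $|c_j|$. Thus $\vartheta\le\sqrt{q/N}\|c\|_2$, and at most $4N/q$ of the $|c_j|$ exceed $\vartheta$. Draw $q$ new indices and return $\widehat M=\frac Nq\sum c_jW_j$, summed over the drawn $j$ with $|c_j|\le\vartheta$.

Put $a=\sqrt{N/q}\,\|c\|_2\max_j\|\cT(W_j)\|$. The omitted coefficients have $\ell_1$-norm at most $2\sqrt{N/q}\|c\|_2$, so $\|\cT(\E\widehat M-M)\|\le2a$. The $q$ summands of $\cT(\widehat M)$ satisfy the hypothesis of Lemma~\ref{lem:tropp}(b) with this $a$. This proves the first bound, and the second follows in the same way.
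\end{proof}

\subsection{Correctness}\label{sub:correct}

We may assume $k\ge1$, since the guarantee for $k=1$ implies it for smaller $k$. It suffices to prove an error bound $\lesssim\eps$ when $1/\eps$ exceeds a large power of $\log n$; afterwards we rescale $\eps$. Put
\[
r=\lceil k/\eps^2\rceil,\qquad q=nr.
\]
If $r>n/2$, we recover $U$ and $S$ with $n$ products each and answer exactly in time $O(mn^2)$. Otherwise \textsc{Initialize} computes $\Pi$ from Lemma~\ref{lem:heavy} and draws the basis $(W_j)$. We condition on \eqref{eq:flat} for the maps $I$, $P$ and $\cT$. If $nk<m$, it also builds the map $\Psi$ described below.

For the analysis of a query, normalize $\|(U,S)\|_k=1$.

\paragraph{Step 1: Make the input explicit.}
Replace $U$ by $QUQ$, with $Q$ from Lemma~\ref{lem:hmt}, and do the same for $S$. Each of the two changes $E$ satisfies $\|E\|=O(\sqrt k/r)$ and $\|E\|_{\tr}\le2\sqrt k$, hence $\|E\|_F=O(\eps)$. By \eqref{eq:dual}, this changes $PU-P^\perp S=PU+PS-S$ by $O(\eps)$ in $\|\cdot\|_k^*$. The new matrices satisfy
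\[
\|PU\|_F,\|P^\perp S\|_F\le2,\qquad\|S\|_{\tr}\le\sqrt k,\qquad\|U\|_F\le\beta\sqrt k .
\]

\paragraph{Step 2: Estimate $PU$.}
Compute $\widehat U=\textsc{Sample}(U)$ and $y=\cA(U-\Pi U\Pi)+\cA(\Pi\widehat U\Pi)$. Then $\cA^*y-PU=PE$ for $E=\cT(\widehat U-U)$. By Lemmas~\ref{lem:heavy} and~\ref{lem:sample} and $\beta^2m\le n$,
\[
\|E\|\lesssim\sqrt{\frac m{rq}}\,\beta\sqrt k\le\frac{\sqrt k}r,\qquad\|E\|_F\lesssim\sqrt{\frac mq}\,\beta\sqrt k\le\eps .
\]
So $\|\cA^*y-PU\|_k^*\lesssim\eps$ by \eqref{eq:dual}, and $\|\cA^*y\|_F\le3$. Our estimate is $\textsc{Sample}(\cA^*y)$. It differs from $\cA^*y$ by $\lesssim\sqrt{n/q}\le\eps/\sqrt k$ in operator norm, hence by $\lesssim\eps$ in $\|\cdot\|_k^*$.

\paragraph{Step 3, case $nk\ge m$: Estimate $P^\perp S$.}
Start with $y_0=0$ and iterate
\[
M_i:=S-\cA^*y_i,\qquad\widehat M_i=\textsc{Sample}(M_i),\qquad y_{i+1}=y_i+\cA\widehat M_i .
\]
Then $M_{i+1}=P^\perp S-P(\widehat M_i-M_i)$. Since $\sqrt{m/q}\le\eps$, Lemma~\ref{lem:sample} gives $\|M_{i+1}\|_F\le2+\|M_i\|_F/2$. So $\|M_i\|_F\le5$ from some $i=O(\log n)$ on. For such $i$, the bound $v(P)\le n$ gives $\|M_{i+1}-P^\perp S\|\lesssim\sqrt{n/q}$. Our estimate is $\widehat M_{i+1}$. It is within $\lesssim\eps/\sqrt k$ of $P^\perp S$ in operator norm, which suffices by \eqref{eq:dual}.

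\paragraph{Step 3, case $nk<m$: Estimate $P^\perp S$.}
Here we use one fixed sketch for all queries. Consider the convex symmetric set
\[
\cK:=\{P^\perp M:\ \|M\|_{\tr}\le\sqrt k,\ \|P^\perp M\|_F\le2\}.
\]
It contains $P^\perp S$. Since $\beta\sqrt k<1$, it also contains $P^\perp(U'-S')$ whenever $\|(U',S')\|_k\le1$. We construct $\Psi$ that vanishes on $L$ and preserves inner products on $\cK$ up to $O(\eps)$. Then $\ip{\Psi^\top\Psi S-P^\perp S}{U'-S'}=O(\eps)$ for all these $(U',S')$, so $\Psi^\top\Psi S$ is the desired estimate.

By Jensen's inequality, projecting a standard Gaussian $g$ orthogonally does not increase the expectation of any seminorm. So $\cK$ has width at most $\sqrt k\,\E\|P^\perp g\|\le\sqrt k\,\E\|g\|=O(\sqrt{nk})$. The sum of $\cK$ and the unit ball of $L$ therefore has width $O(\sqrt m)$. Let $\Psi_1$ be the map of Lemma~\ref{lem:ors} for this sum. It has $q_1=\tO(m/\eps^2)$ rows, and we take $q_1$ to be a power of two. Let $Q_1$ project orthogonally onto $\Psi_1L$. For $x\in\cK$ and a unit $Y\in L$ we have $|\ip{\Psi_1x}{\Psi_1Y}|\le2\eps$ and $\|\Psi_1Y\|_2^2\ge1-\eps$, so $\|Q_1\Psi_1x\|_2=O(\eps)$. Thus $(I-Q_1)\Psi_1$ has both required properties.

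It remains to reduce the number of rows. Since $(I-Q_1)\Psi_1$ vanishes on $L$, the image of $\cK$ under it has width at most
\[
\sqrt k\,\E\|\Psi_1^\top(I-Q_1)g\|\le\sqrt k\,\E\|\Psi_1^\top g\|\lesssim\sqrt{nk}.
\]
The last step is Lemma~\ref{lem:tropp}(a): as in \eqref{eq:flat}, w.h.p.\ every row of $\Psi_1$ is a matrix of operator norm $\lesssim\sqrt{n/q_1}$. Let $\Psi_2$ be the map of Lemma~\ref{lem:ors} for this image, with $q_2=\tO(nk/\eps^2)$ rows, and put $\Psi=\Psi_2(I-Q_1)\Psi_1$.

\medskip
The answer is the symmetric part of the difference of the two estimates. Taking the symmetric part does not affect $\|\cdot\|_k^*$. The events on which we conditioned during \textsc{Initialize} do not involve the queries, and all other randomness is fresh. So the guarantee holds for adaptive queries.

\subsection{Complexity}\label{sub:time}

Let the columns of $Z$ be an orthonormal basis of $\ker\Pi$. \textsc{Initialize} stores all $A_iZ$, all $\ip{A_i}{W_j}$ and all $\ip{\Pi A_i\Pi}{W_j}$. If $nk<m$, it also stores the $q_2\times q_1$ matrix $\Psi_2(I-Q_1)$, which takes $m^\omega n^{o(1)}\eps^{-O(1)}$ time to compute. Together with Lemma~\ref{lem:heavy}, this is within the claimed bound.

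Step 1 takes $O(r)$ products and $O(n^2r)$ time. In Step 2 we write $U-\Pi U\Pi=ZY^\top+YZ^\top$ with $Y=UZ-\frac12ZZ^\top UZ$. Its inner product with $A_i$ is $2\ip{A_iZ}Y$, so all $m$ of them cost $O(mnr)$. Using the tables, one coefficient of $\cA^*y$ costs $O(m)$, and $\cA\widehat M$ or $\cA(\Pi\widehat M\Pi)$ costs $O(mq)$. The matrices $\cA^*y$ and $M_i$ are never formed. Changes of basis and $\Psi_1$ cost $\tO(n^2)$, and applying $\Psi_2(I-Q_1)$ costs $q_1q_2=\tO(mnk/\eps^4)$. This completes the proof of Theorem~\ref{thm:ds}.\qed

\section{Central Path Method}\label{sec:path}

We now prove Theorem~\ref{thm:main}. Call $(X,S)$ \emph{$\mu$-centered} if $X\succ0$ is feasible, $S=C-\sum y_iA_i\succ0$ for some $y$, and
\[
\lambda_{\min}(XS)\ge\mu,\qquad\ip XS\le2n\mu .
\]
A \emph{phase} turns a $\mu$-centered pair into a $\mu/5$-centered pair. Section~\ref{sub:eq} reduces a phase to one equation, Section~\ref{sub:rec} solves this equation, and Section~\ref{sub:final} adds up the costs.

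\subsection{Reducing a Phase to One Equation}\label{sub:eq}

We use the scaling of \cite{NT97}. Take $W\succ0$ with $WSW=X$. Replace $X$ by $W^{-1/2}XW^{-1/2}$ and $S$ by $W^{1/2}SW^{1/2}$, and multiply both by $2/\sqrt\mu$. They become the same matrix $V$, with $V\succeq2I$ and $\|V\|_F^2\le8n$. Let $L$ be the span of the $W^{1/2}A_iW^{1/2}$. The linear constraints now read $X\in V+L^\perp$ and $S\in V+L$. For such pairs $\ip{X-V}{S-V}=0$, that is,
\begin{equation}\label{eq:gap}
\ip XS=\ip V{X+S}-\|V\|_F^2 .
\end{equation}
In these coordinates we need a $4/5$-centered pair. Define
\[
s(\theta)=e^{-\theta},\qquad x(\theta)=\beta n\ln\Big(1+\frac{e^\theta}{\beta n}\Big),\qquad u(\theta)=\beta\,x(\theta).
\]
So $x$ is the exponential function with its slope capped at $\beta n$. The cap will give us the third term of $\|\cdot\|_k$. From $z/(1+z)\le\ln(1+z)\le z$ and $\ln z\le\ln(1+z)$ we get
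\begin{equation}\label{eq:scalar}
\frac1{s+1/(\beta n)}\le x\le\frac1s,\qquad\theta\le\ln n+\frac x{\beta n},\qquad0<u'\le\min\{u,\beta^2n\},\qquad u'-s'\ge\frac\beta2 .
\end{equation}
Let $\varphi$ be an antiderivative of $u-s$, and put
\begin{gather*}
F(\Theta):=P(u(\Theta)-\beta V)-P^\perp(s(\Theta)-V),\qquad\Phi(\Theta):=\tr\varphi(\Theta),\\
D(\Theta,\Theta'):=\Phi(\Theta)-\Phi(\Theta')-\ip{\nabla\Phi(\Theta')}{\Theta-\Theta'},\qquad\sz(\Theta):=\big(\tr u(\Theta)+\tr s(\Theta)\big)^{1/2},\\
\rho_\sigma(\Theta,\Theta')^2:=\|F(\Theta)-F(\Theta')\|_F^2+\sigma D(\Theta,\Theta'),\qquad
\Delta(\Theta,\Theta'):=\big(u(\Theta)-u(\Theta'),\,s(\Theta)-s(\Theta')\big).
\end{gather*}
The function $\Phi$ is strictly convex, with $\nabla\Phi(\Theta)=u(\Theta)-s(\Theta)$.

\begin{lemma}\label{lem:basic}
Let $\nu\ge n$, $\sigma>0$ and $k=4\nu/\sigma$. For symmetric $\Theta,\Theta'$, write $D,\rho,\Delta$ for the quantities above.
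\begin{enumerate}
\item[(a)] $\ip{F(\Theta)-F(\Theta')+\sigma(\Theta-\Theta')}{\nabla\Phi(\Theta)-\nabla\Phi(\Theta')}\ge\rho^2$.
\item[(b)] $|\sz(\Theta)-\sz(\Theta')|\le\sqrt D$.
\item[(c)] If $\sz(\Theta')^2\le\nu$, then $\|\Delta\|_k\le\rho+\rho^2/\sqrt{\sigma\nu}$. If also $\sz(\Theta)^2\le\nu$, then $\|\Delta\|_k\le\rho$.
\item[(d)] If $\sz(\Theta)^2,\sz(\Theta')^2\le\nu$ and $\nu,\sigma,1/\sigma\le n^{O(1)}$, then $\rho$, $\|\Delta\|_k$ and $\|\Theta-\Theta'\|_F$ agree up to factors $n^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Delta=(U,S)$. Then $F(\Theta)-F(\Theta')=PU-P^\perp S$, and
\[
\ip{PU-P^\perp S}{U-S}=\|PU-P^\perp S\|_F^2-\ip US .
\]
Since $u$ increases and $s$ decreases, \eqref{eq:double} gives $\ip US\le0$. Also $\ip{\Theta-\Theta'}{U-S}=D+D(\Theta',\Theta)$. This proves (a).

In the notation of \eqref{eq:double}, $D=\sum_{i,j}p_{ij}\int(|u(t)-u(\theta'_j)|+|s(t)-s(\theta'_j)|)\,dt$, where $t$ ranges between $\theta_i$ and $\theta'_j$. Both $g=u$ and $g=s$ satisfy $|g'|\le g$. So the derivative of $(\sqrt{g(t)}-\sqrt{g(\theta')})^2$ in $t$ is at most $|g(t)-g(\theta')|$ in absolute value. The same holds for $(u(t)-u(\theta'))^2/(2\beta^2n)$ with $g=u$. Hence
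\[
\|u(\Theta)^{1/2}-u(\Theta')^{1/2}\|_F^2+\|s(\Theta)^{1/2}-s(\Theta')^{1/2}\|_F^2\le D,\qquad\|U\|_F^2\le2\beta^2nD .
\]
The first bound gives (b). With $M^2-N^2=M(M-N)+(M-N)N$ and Cauchy--Schwarz, it also gives $\|U\|_{\tr}+\|S\|_{\tr}\le\sqrt D\,(\sz(\Theta)+\sz(\Theta'))$. Now (c) follows from (b) and $k=4\nu/\sigma\ge4n/\sigma$.

In (d), both spectra lie in $[-\ln\nu,\infty)$, where $\beta/2\le u'+|s'|\le2\nu$. So $\sqrt D$, $\|U-S\|_F$ and $\|U\|_F+\|S\|_F$ all agree with $\|\Theta-\Theta'\|_F$ up to polynomial factors.
\end{proof}

For every symmetric $G$ and $\sigma>0$, the map $\Theta\mapsto G+F(\Theta)+\sigma\Theta$ has exactly one root. Uniqueness follows from (a). For existence, use $Y=\nabla\Phi(\Theta)$ as the variable; it ranges over all symmetric matrices. By the proof of (a), the inner product of the map with $Y-\nabla\Phi(0)$ is at least $\sigma D(0,\Theta)-O(1+\|Y\|_F)$. Up to a constant, $D(0,\Theta)$ is the convex conjugate $\Phi^*(Y)$, which grows superlinearly because $\Phi$ is finite. So the map points outward on a large sphere, and Brouwer's theorem gives a root.

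\begin{lemma}\label{lem:phase}
Let $\eta=1/(1000\ln n)$ and $\sigma_0=\beta\eta$, and let $\Theta^*$ be the root of $F(\Theta)+\sigma_0\Theta$.
\begin{enumerate}
\item[(a)] There is $n\le\nu_0=O(n\log n)$, depending only on $n$, with $\sz(\Theta^*)^2\le\nu_0$ and $\rho_{\sigma_0}(-\ln V,\Theta^*)^2\le\sigma_0\nu_0$.
\item[(b)] From any $\Theta$ with $\|\Theta-\Theta^*\|_F\le n^{-3}$ we obtain a $4/5$-centered pair in time $O(\bar mn^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $\Theta$, the pair
\[
X':=V+P^\perp(x(\Theta)+\eta\Theta-V),\qquad S':=V+P(s(\Theta)-\beta\eta\Theta-V)
\]
satisfies the linear constraints. At $\Theta=\Theta^*$, applying $P$ and $P^\perp$ to the equation shows that $X'=x(\Theta^*)+\eta\Theta^*$ and $S'=s(\Theta^*)-\beta\eta\Theta^*$. For all real $\theta$,
\[
(x+\eta\theta)(s-\beta\eta\theta)\le1+\eta|\theta|e^{-|\theta|}\le1+\eta,\qquad(x+\eta\theta)+(s-\beta\eta\theta)\ge(1-\eta)(x+s).
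\]
So $\ip{X'}{S'}\le(1+\eta)n$. By \eqref{eq:gap} and $V\succeq2I$, we get $\tr x(\Theta^*)+\tr s(\Theta^*)\le\frac{9+\eta}{2(1-\eta)}n\le5n$. Together with \eqref{eq:scalar} this gives
\begin{equation}\label{eq:range}
\Theta^*\succeq-\ln(5n)I,\qquad\beta\Theta^*\preceq(5+\ln n)I,\qquad\|\Theta^*\|_F\le\sqrt n\ln(5n)+5/\beta=O(\sqrt n\log n).
\end{equation}

(a) We have shown $\sz(\Theta^*)^2\le5n$. Let $\Theta_0=-\ln V$. Then $s(\Theta_0)=V$ and $0\preceq x(\Theta_0)\preceq I$, so $\|F(\Theta_0)\|_F=O(\beta\sqrt n)$. Also $\|F(\Theta^*)\|_F=\sigma_0\|\Theta^*\|_F=O(\beta\sqrt n)$, and $\beta^2n=O(\sigma_0n\log n)$. Finally,
\[
D(\Theta_0,\Theta^*)\le\ip{\Theta^*}{\nabla\Phi(\Theta^*)}+\|\Theta_0\|\,\|\nabla\Phi(\Theta^*)\|_{\tr}+\|\Theta^*-\Theta_0\|_F\|\nabla\Phi(\Theta_0)\|_F .
\]
Each term is $O(n\log n)$ by \eqref{eq:range}, the trace bound, and $\|V\|_F^2\le8n$.

(b) Moving from $\Theta^*$ to $\Theta$ changes $X'$ and $S'$ by $O(n^{-2})$ in Frobenius norm. By \eqref{eq:range} and \eqref{eq:gap}, we then have $X'\succeq x(\Theta^*)-0.01I$, $S'\succeq s(\Theta^*)-0.01I$ and $\ip{X'}{S'}\le1.01n$. Return
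\[
X^+=(X'+0.02V)/1.02,\qquad S^+=(S'+0.02V)/1.02 .
\]
We have $1.02X^+\succeq x(\Theta^*)$, and $1.02S^+\succeq s(\Theta^*)+0.03I\succeq x(\Theta^*)^{-1}$ by \eqref{eq:scalar}. So $\lambda_{\min}(X^+S^+)\ge1.02^{-2}>4/5$. The right side of \eqref{eq:gap} is affine, so $\ip{X^+}{S^+}\le(1.01n+0.16n)/1.02<\frac85n$.
\end{proof}

\subsection{Solving the Equation Recursively}\label{sub:rec}

Let $B=\lceil e^{\sqrt{\ln n}}\rceil$, $\sigma_j=B^j\sigma_0$ and $\nu_j=100^j\nu_0$. Let $J$ be the least integer with $16\nu_J/\sigma_J\le B^{-4}$, and put $\nu=\nu_J$ and $k_j=4\nu/\sigma_j$. Then
\[
J=O(\sqrt{\log n}),\qquad\nu=n^{1+o(1)},\qquad k_0,\,B^J\le n^{1+o(1)}/\beta .
\]
For $0\le j<J$ we use a procedure $\textsc{Diff}_j(\Theta,\Theta')$. Whenever $\sz(\Theta)^2,\sz(\Theta')^2\le\nu$, it satisfies w.h.p.
\begin{equation}\label{eq:diff}
\|\textsc{Diff}_j(\Theta,\Theta')-(F(\Theta)-F(\Theta'))\|_{k_j}^*\le B^{-3}\,\|\Delta(\Theta,\Theta')\|_{k_j}.
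\end{equation}
For $j=0$ it computes the difference exactly, in time $O(\bar mn^2)$. For $j\ge1$ it queries the data-structure of Theorem~\ref{thm:ds}, with $u$ and $s$ replaced by polynomials. Lemma~\ref{lem:poly} shows that this takes $\bar mn\lceil k_j\rceil n^{o(1)}$ time. In this subsection we assume that all calls satisfy \eqref{eq:diff}.

\begin{algorithm}[ht]
\caption{Recursive solver. Here $T=\Theta(B\log n)$ and $T'=\Theta(\log n)$, with large constants.}\label{alg}
\begin{algorithmic}[1]
\Procedure{Solve}{$j,\Theta,G$}
\If{$j=J$} \Return $\Theta-G/\sigma_J$ \EndIf
\For{$T'$ rounds}
  \State $\Theta_0\gets\Theta$, \quad $G_0\gets G$
  \For{$t=0,\dots,T-1$}
    \State $\Theta_{t+1}\gets\textsc{Solve}(j+1,\Theta_t,G_t)$
    \State $G_{t+1}\gets G_0+\textsc{Diff}_j(\Theta_{t+1},\Theta_0)+\sigma_j(\Theta_{t+1}-\Theta_0)$
  \EndFor
  \State $\Theta\gets\Theta_T$, \quad $G\gets G_T$
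\EndFor
\State \Return $\Theta$
\EndProcedure
\end{algorithmic}
\end{algorithm}

The call $\textsc{Solve}(j,\Theta_0,G)$ of Algorithm~\ref{alg} looks for the root of its \emph{residual map}
\[
\cR(\Theta):=G+F(\Theta)-F(\Theta_0)+\sigma_j(\Theta-\Theta_0).
\]
We first bound the effect of a single inexact step. On level $j$ we abbreviate $\sigma=\sigma_j$, $k=k_j$ and $\rho=\rho_{\sigma_j}$.

\begin{lemma}\label{lem:step}
Let $\sz(\Xi)^2\le\nu$ and $a\ge0$. Suppose $e:=\|\cR(\Theta')-\cR(\Xi)+a\sigma(\Theta'-\Theta)\|_k^*\le\sqrt{\sigma\nu}/4$. Then
\[
\tfrac12\rho(\Theta',\Xi)^2+a\sigma\big(D(\Theta',\Xi)+D(\Theta,\Theta')\big)\le a\sigma D(\Theta,\Xi)+e^2 .
\]
\end{lemma}

\begin{proof}
Let $\rho=\rho(\Theta',\Xi)$. Take the inner product of the matrix inside the norm with $\nabla\Phi(\Theta')-\nabla\Phi(\Xi)$. By Lemma~\ref{lem:basic}(c), it is at most $e(\rho+\rho^2/\sqrt{\sigma\nu})\le e^2+\rho^2/2$. By Lemma~\ref{lem:basic}(a) and the definition of $D$, it is at least $\rho^2+a\sigma(D(\Theta',\Xi)+D(\Theta,\Theta')-D(\Theta,\Xi))$.
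\end{proof}

\begin{lemma}\label{lem:solve}
Consider a call $\textsc{Solve}(j,\Theta_0,G)$ with residual map $\cR$ and root $\Theta^*$. Let $\rho_0=\rho(\Theta_0,\Theta^*)$, and suppose $\sz(\Theta^*)^2\le\nu_j$ and $\rho_0^2\le\sigma_j\nu_j$. Then the output satisfies $\|\cR(\Theta)\|_{k_j}^*\le B^{-2}\rho_0$. For $j=0$ it also satisfies $\|\Theta-\Theta^*\|_F\le n^{-3}$.
\end{lemma}

\begin{proof}
We use downward induction on $j$.

\paragraph{Base case.}
For $j=J$ we have $\sigma\ge16\nu$ and $\sqrt k\le B^{-2}/2$. The output satisfies $\Theta-\Theta^*=(F(\Theta^*)-F(\Theta_0))/\sigma$, which has Frobenius norm at most $\rho_0/\sigma\le1$. On $[-1-\ln\nu,\infty)$, the functions $u$ and $s$ are $\nu$- and $3\nu$-Lipschitz, so $\|F(\Theta)-F(\Theta^*)\|_F\le\rho_0$. Since $\cR(\Theta)=F(\Theta)-F(\Theta_0)$, \eqref{eq:dual} gives $\|\cR(\Theta)\|_k^*\le2\sqrt k\rho_0\le B^{-2}\rho_0$.

\paragraph{The iterates of one round stay bounded.}
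Let $j<J$. For now, let $\cR$, $\Theta^*$ and $\rho_0$ refer to the pair $(\Theta_0,G_0)$ at the start of a round, and assume only $\sz(\Theta^*)\le2\sqrt{\nu_j}$ and $\rho_0^2\le\sigma\nu_j$. We show by induction on $t$ that
\begin{equation}\label{eq:inv}
\sigma D(\Theta_t,\Theta^*)\le\rho_0^2,\qquad\rho(\Theta_t,\Theta^*)^2\le2B\rho_0^2 .
\end{equation}
This is clear for $t=0$. Given \eqref{eq:inv}, Lemma~\ref{lem:basic}(b) shows $\sz(\Theta_t)\le3\sqrt{\nu_j}\le\sqrt\nu$. Part (c) and the triangle inequality through $\Theta^*$ then show $\|\Delta(\Theta_t,\Theta_0)\|_k\le2\sqrt B\rho_0$. By \eqref{eq:diff}, the error $E_t:=G_t-\cR(\Theta_t)$ satisfies
\begin{equation}\label{eq:err}
\|E_t\|_k^*\le2B^{-2.5}\rho_0 .
\end{equation}

The residual map of the recursive call is $\Theta\mapsto\cR(\Theta)+E_t+(B-1)\sigma(\Theta-\Theta_t)$. Let $\Theta^+$ be its root. Lemma~\ref{lem:step} with $\Xi=\Theta^*$ and $a=B-1$ gives
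\[
\tfrac12\rho(\Theta^+,\Theta^*)^2+(B-1)\sigma\big(D(\Theta^+,\Theta^*)+D(\Theta_t,\Theta^+)\big)\le B\rho_0^2 .
\]
Hence $\sz(\Theta^+)\le4\sqrt{\nu_j}$ and $\|F(\Theta_t)-F(\Theta^+)\|_F^2\le8B\rho_0^2$. It follows that $\rho_{B\sigma}(\Theta_t,\Theta^+)^2\le10B\rho_0^2\le\sigma_{j+1}\nu_{j+1}$, so the induction hypothesis applies to the recursive call. Its final residual is at most $B^{-2}\sqrt{10B}\rho_0$ in $\|\cdot\|_{k/B}^*$, and thus at most $\sqrt{10}\rho_0/B$ in $\|\cdot\|_k^*$. With \eqref{eq:err},
\begin{equation}\label{eq:prox}
\|\cR(\Theta_{t+1})+(B-1)\sigma(\Theta_{t+1}-\Theta_t)\|_k^*\le4\rho_0/B .
\end{equation}
Lemma~\ref{lem:step} now gives $\frac12\rho(\Theta_{t+1},\Theta^*)^2+(B-1)\sigma D(\Theta_{t+1},\Theta^*)\le(B-\frac12)\rho_0^2$. Since $\rho^2\ge\sigma D$, this proves \eqref{eq:inv} for $t+1$.

\paragraph{One round halves the distance.}
The next round has residual map $\cR+E_T$. Let $\Theta^\circ$ be its root. Lemma~\ref{lem:step} with $a=0$, together with \eqref{eq:err}, gives $\rho(\Theta^\circ,\Theta^*)\le\rho_0/2$. Therefore
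\begin{equation}\label{eq:drift}
\sz(\Theta^\circ)\le\sz(\Theta^*)+\rho_0/(2\sqrt\sigma).
\end{equation}
Put $d_t=\sigma D(\Theta_t,\Theta^\circ)$. By Lemma~\ref{lem:basic}(d) and the triangle inequality for $\|\cdot\|_F$, we have $d_0\le n^{O(1)}\rho_0^2$. We apply Lemma~\ref{lem:step} to the same steps again, now with $\Xi=\Theta^\circ$. By \eqref{eq:err} and \eqref{eq:prox} we have $e\le5\rho_0/B$, so
\[
(B-\tfrac12)\,d_{t+1}\le\tfrac12\rho(\Theta_{t+1},\Theta^\circ)^2+(B-1)d_{t+1}\le(B-1)d_t+25\rho_0^2/B^2 .
\]
Thus $d_{T-1}\le(1-\frac1{2B})^{T-1}d_0+50\rho_0^2/B^2\le51\rho_0^2/B^2$. The case $t=T-1$ then gives $\rho(\Theta_T,\Theta^\circ)^2\le102\rho_0^2/B\le\rho_0^2/4$.

\paragraph{All rounds.}
Return to the notation of the statement. After $i$ rounds, the distance to the current root is at most $2^{-i}\rho_0$. By \eqref{eq:drift}, the size of the root grows by at most $\rho_0/\sqrt\sigma\le\sqrt{\nu_j}$ in total, so our assumptions hold in every round. The final $G$ is the value of the final residual map at the output $\Theta$. By Lemma~\ref{lem:basic}(d) and \eqref{eq:dual}, $\|G\|_k^*\le n^{O(1)}2^{-T'}\rho_0$. This map differs from $\cR$ by the sum of the errors $E_T$ of all rounds, which has norm at most $4B^{-2.5}\rho_0$ by \eqref{eq:err}. Together, $\|\cR(\Theta)\|_k^*\le B^{-2}\rho_0$.

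For $j=0$ all $E_T$ vanish, so the root never moves, and Lemma~\ref{lem:basic}(d) gives the last claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:final}

\paragraph{Correctness of the algorithm}
We start from the centered pair of Lemma~\ref{lem:init}. In each phase we rescale, orthonormalize a basis of $L$, and initialize the data-structures for the levels $1,\dots,J-1$. We then call $\textsc{Solve}(0,\Theta_0,F(\Theta_0)+\sigma_0\Theta_0)$ with $\Theta_0=-\ln V$. Its residual map is $F(\Theta)+\sigma_0\Theta$. There are polynomially many calls to \textsc{Diff}, so by Lemmas~\ref{lem:phase} and~\ref{lem:solve} the phase succeeds w.h.p. We check that the new pair is centered, and repeat the phase if it is not. After $O(\log(n/\delta))$ successful phases, Lemma~\ref{lem:init} gives the desired solution.

\paragraph{Complexity of the algorithm}
The work in a phase outside of \textsc{Solve} is $(\cN+n^3)n^{o(1)}$. The number of calls to $\textsc{Diff}_j$, and of calls to \textsc{Solve} on level $j+1$, is $(TT')^{j+1}=B^jn^{o(1)}$, because $(\log n)^{O(J)}=n^{o(1)}$. Level $j$ therefore costs
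\[
B^j\cdot\bar mn\lceil k_j\rceil\,n^{o(1)}\le\bar mn\,(k_0+B^J)\,n^{o(1)}\le\frac{\bar mn^2}\beta\,n^{o(1)}=(\bar mn)^{1.5}\,n^{o(1)} .
\]
There are $O(\sqrt{\log n})$ levels, and $(\bar mn)^{1.5}\le(mn)^{1.5}+n^3$.\qed

\section{Open Problems}

Theorem~\ref{thm:main} has three limitations. (i) For $m\gg n$ the term $(mn)^{1.5}$ is hidden only by the current bounds on $\cN$, and for $m\ll n$ the term $n^3$ eventually dominates. Can both be removed? (ii) The bound does not improve when the $A_i$ are sparse. (iii) Unlike the solver of \cite{Bra20}, ours is randomized. All randomness is inside Theorem~\ref{thm:ds}, so a deterministic version of that data-structure would give a deterministic SDP solver with the same complexity.

\appendix
\section{Appendix}

The first lemma adapts the usual initialization for linear programs (see \cite{CLS19,Bra20}, and \cite{JKLPS20} for SDPs).

\begin{lemma}\label{lem:init}
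Let $n'\ge n+2$ and $\gamma=\delta/(3n'^2)$. Under the assumptions of Theorem~\ref{thm:main}, one can write down an SDP of order $n'$ with $m+1$ independent constraints and a $2/3$-centered pair, such that every feasible pair with gap at most $\gamma^2$ yields a matrix $X$ as in Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
For a matrix $\bar X\succeq0$ of order $n'$, let $Y$ be its upper left $n\times n$ block and $t$ its last diagonal entry. Let $\bar C=C/\|C\|$, or $\bar C=0$ if $C=0$. Minimize $\gamma\ip{\bar C}Y+t$ subject to
\[
\ip{A_i}Y+t\,(b_i/R-\tr A_i)=b_i/R\quad(i=1,\dots,m),\qquad\tr\bar X-t=n'-1 .
\]
The matrix $\bar X=I$ is feasible. Adding the last constraint matrix to the cost matrix gives the dual slack $\operatorname{diag}(I+\gamma\bar C,I)$, and this pair is $2/3$-centered.

An optimal $X^*$ with $\tr X^*\le R$ extends to a feasible point with $Y=X^*/R$ and $t=0$. So a gap of at most $\gamma^2$ implies $\gamma\ip{\bar C}Y+t\le\gamma\ip{\bar C}{X^*}/R+\gamma^2$. For $X=RY$ this gives $\ip CX\le\OPT+\gamma R\|C\|$. Since $\tr Y\le n'-1$, it also gives $t\le2n'\gamma$. Hence $|\ip{A_i}X-b_i|=t\,|b_i-R\tr A_i|\le\delta(|b_i|+R\|A_i\|)$.
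\end{proof}

\begin{lemma}\label{lem:poly}
For $1\le j<J$, the procedure $\textsc{Diff}_j$ can be implemented in time $\bar mn\lceil k_j\rceil n^{o(1)}$.
\end{lemma}

\begin{proof}
If $\sz(\Theta)^2\le\nu$, then by \eqref{eq:scalar} the spectrum of $\Theta$ lies in $[-\ln\nu,\ \ln n+\nu/(\beta^2n)]$. This interval has length $\ell=(\bar m/n)n^{o(1)}$. The functions $u'$ and $s'$ are analytic and $O(\nu)$ within complex distance $1$ of it. This region contains a Bernstein ellipse with parameter $1+\Omega(1/\ell)$. So for any constant $c$, Chebyshev interpolants of degree $O(\ell\log n)$ approximate $u'$ and $s'$ on the interval up to $n^{-c}$ \cite[Theorem 8.2]{Tre13}.

Integrate these polynomials, and let $\widetilde\Delta$ be the pair $\Delta(\Theta,\Theta')$ with the results in place of $u$ and $s$. By \eqref{eq:double}, each component of $\widetilde\Delta-\Delta$ has Frobenius norm at most $n^{-c}\|\Theta-\Theta'\|_F$. By Lemma~\ref{lem:basic}(d), this is at most $n^{O(1)-c}\|\Delta\|_{k_j}$. So for large $c$, the answer to $\textsc{Query}(\widetilde\Delta)$ with $k=k_j$ and $\eps=B^{-3}/2$ satisfies \eqref{eq:diff}. One matrix-vector product with a component of $\widetilde\Delta$ costs $\tO(n^2\ell)=\bar mn\cdot n^{o(1)}$, and the claim follows from Theorem~\ref{thm:ds}.
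\end{proof}

\end{document}
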